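\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[all]{xy}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem*{out}{Outline}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title{Poincar\'e surgery without embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, manifold-free proof of the Fundamental Theorem of Poincar\'e
surgery. No sphere is embedded and no geometric surgery is performed. The
cobordism is obtained by attaching cells to the source of the normal map and
choosing a section over its target. The argument is the same for all
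fundamental groups and all dimensions $d\ge 3$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Poincar\'e surgery asks how much of the surgery theory of manifolds survives
when only Poincar\'e duality is retained. Its central assertion is that a normal
map with trivial surgery obstruction is cobordant to a homotopy equivalence.
Klein has recently proved this without manifolds \cite{K1}, \cite{K2}, by
running the classical argument with Poincar\'e embeddings in place of smooth
ones.

The purpose of this paper is to show that the embeddings, and with them the
classical argument, can be omitted.

\subsection{The Fundamental Theorem}
Let $X$ be a connected Poincar\'e space of dimension $d$, with Spivak fibration
$\xi$, fundamental group $\pi$ and orientation character $w$. A
\emph{Poincar\'e normal map} $(f,b)\colon M\to X$ is a degree one map from a
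Poincar\'e space $M$, together with an identification $b$ of the Spivak
fibration of $M$ with $f^*\xi$. As in \cite[\S6]{K1}, its surgery obstruction
\[
\sigma(f,b)\in L_d(\pi,w)
\]
is the cobordism class of Ranicki's quadratic kernel (see \S\ref{sec:obstruction}).

\begin{bigthm}[Fundamental Theorem]\label{thm:main}
Assume $d\ge3$. A Poincar\'e normal map $(f,b)\colon M^d\to X^d$ with
$\sigma(f,b)=0$ is normally cobordant to a homotopy equivalence, namely to the
identity map of $X$.
\end{bigthm}

This contains \cite[thm.~A]{K1}, in which $\pi$ is trivial and $d=5$ or
$d\ge7$. It also contains \cite[thm.~A]{K2}, in which $\pi$ is arbitrary and
$d\ge8$. We do not treat the realization and transversality theorems of those
papers. A reader who wants only the simply connected case may erase every tilde
and every $w$ below, and put $\Lambda=\Z$.

\subsection{Historical background}
The theorem was announced by Quinn \cite{Q1}, whose homotopical argument turned
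out to have a gap. The treatments of Jones \cite{Jones}, Hodgson \cite{Hodgson}
and Hausmann--Vogel \cite{HV} depend on manifold theory; see \cite[\S1.3]{K1}
for an account.

The closest earlier work is Klein's. The proof in \cite{K1} rests on Poincar\'e
embedding theorems from three previous papers, a study of framing obstructions
in $\pi_*(G/G_k)$, and a comparison of three definitions of the surgery
obstruction. It then kills the surgery kernel one sphere at a time, with a
separate argument for each residue of $d$ modulo $4$. The sequel \cite{K2} uses
the embedding theorems too, and in odd dimensions it adds Heegaard
decompositions and formations. None of this is needed here.

\subsection{Remarks on the approach}
In the Poincar\'e category the far end of the desired cobordism $W$ is known in
advance: it is $X$. So we look for a factorization $M\to W\to X$ of $f$ and a
section $s\colon X\to W$ such that $(W;M,sX)$ satisfies duality.

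An algebraic null cobordism of the kernel prescribes the chain complex of $W$,
and we attach cells to $M$ accordingly. The normal invariant of $M$ is a
\emph{stable} section of $W\to X$. The fiber is about $d/2$-connected, so the
stable Hopf invariant is the only obstruction to deforming it to a true section.
But the Hopf invariant is also what defines the quadratic kernel, and the null
cobordism says that it bounds in $W$. This gives $s$. The transfer formula for
the Hopf invariant then shows that the cap product of $W$ is the duality map of
the null cobordism.

The tools are not new. Besides elementary homotopy theory, we use Ranicki's
algebraic theory \cite{R1}, \cite{R2}, the stable Hopf invariant in the form due
to Crabb and Ranicki \cite{CR}, and Poincar\'e duality for parametrized spectra
\cite{Kdual}. The first two are also used in \cite{K1}. The cell attaching lemma
is a variant of an argument of Wall \cite{Wall}. The study of sections by
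fiberwise stabilization is taken from \cite{CJ}, \cite{KW}, and Klein applied
fiberwise methods to Poincar\'e embeddings in \cite{Kcomp}. The idea of
realizing a highly connected algebraic null cobordism by spaces appears, for
normal spaces of dimension at least $4$, in Quinn's preprint
\cite[thm.~3.5]{Q2}; we do not use that statement. What this paper contributes
is the reduction of the Fundamental Theorem to the choice of one section.

\begin{out}
Section \ref{sec:prelim} fixes conventions and recalls the Hopf invariant.
Section \ref{sec:obstruction} describes the surgery obstruction by means of a
stable section. Section \ref{sec:cells} proves the cell attaching lemma, which
yields both $W$ and $s$. Theorem \ref{thm:main} is proved in section
\ref{sec:proof}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Spaces have the homotopy type of CW complexes. Poincar\'e spaces and pairs are
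homotopy finite and satisfy duality for all local coefficients. Fibers,
quotients, pullbacks, colimits and tensor products are taken in the homotopy
invariant sense, and commutative diagrams and natural transformations come with
coherent homotopies. We usually omit $\Sigma^\infty$ from the notation.

A map is \emph{$r$-connected} if its fibers are $(r-1)$-connected. For spectra
and chain complexes this says that its cofiber is $r$-connected. If $g'g$ is
$r$-connected and $g$ is $(r-1)$-connected, then $g'$ is $r$-connected.

\begin{lem}\label{lem:fiber}
Let $\mathcal E$ be a parametrized spectrum with $(r-1)$-connected fibers over a
$1$-connected space $B$. Then each fiber inclusion
$\mathcal E_x\to\colim_B\mathcal E$ is $(r+1)$-connected.
\end{lem}

\begin{proof}
Up to homotopy, $B$ is built from $x$ with cells of dimension $k\ge2$. Each of
these contributes a copy of $\Sigma^k\mathcal E_x$ to the cofiber.
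\end{proof}

Put $\Lambda=\Z[\pi]$, with the $w$-twisted involution. A chain complex over
$\Lambda$ is \emph{finite of dimension $\le r$} if it is equivalent to a bounded
complex of finitely generated free modules which vanishes above degree $r$.

For a space $V$ over $X$, let $\tilde V$ be the pullback of the universal cover
of $X$, and let $V^\xi$ be the Thom spectrum of the pullback of $\xi$. For a
chain complex $C$ over $\Lambda$ and a spectrum $Y$ with $\pi$-action, set
\[
H^w_*(C)=H_*(\Z^w\otimes_\Lambda C),\qquad H^w_*(Y)=H^w_*(C_*(Y)).
\]
Thus $H_*^w(\tilde V_+)=H_*(V;\Z^w)\cong H_*(V^\xi)$. Write
\[
D_2Y=(Y\wedge Y)_{h\Z_2},\qquad D_2C=(C\otimes_\Z C)_{h\Z_2},
\]
with $\pi$ acting diagonally, so that $C_*(D_2Y)\simeq D_2C_*(Y)$. The transfers
$D_2Y\to Y\wedge Y$ and $D_2C\to C\otimes_\Z C$ are denoted by $\tr$.

\subsection{Normal maps}\label{subsec:normal}
We use $b$ to identify the Spivak fibration of $M$ with $f^*\xi$, and then drop
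$b$ from the notation. The Spivak structure of $M$ includes a \emph{normal
invariant} $\alpha_M\in\pi_d(M^\xi)$ with Hurewicz image $[M]$. As $f$ has degree
one,
\[
\alpha_X:=f_*\alpha_M\in\pi_d(X^\xi)
\]
is a normal invariant for $X$, and it is the one we use.\footnote{In \cite{K1}
the normal invariant of $X$ is fixed beforehand, and $\sigma$ is defined after
$b$ has been changed by the self-equivalence of $\xi$ that carries $f_*\alpha_M$
to it. This gives the same umkehr map, and so the same $\sigma$.}

To construct a normal cobordism from $f$ to the identity it suffices to give
\begin{itemize}
\item a homotopy finite pair $(W,\partial W)$ with $\partial W=M\amalg X'$,
where $X'$ is a copy of $X$,
\item a map $p\colon W\to X$ extending $f\amalg\mathrm{id}$, and
\item a class $\beta\in\pi_{d+1}(W^\xi,(\partial W)^\xi)$ with boundary
$\alpha_M-\alpha_X$, whose Hurewicz image makes $(W,\partial W)$ a Poincar\'e
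pair.
\end{itemize}
For then $p^*\xi$ is the Spivak fibration of $W$, and $p$ together with any map
$(W;M,X')\to(I;0,1)$ defines a normal map of triads to $X\times I$.

\subsection{The stable Hopf invariant}
For a based space $Y$, put $QY=\Omega^\infty\Sigma^\infty Y$, and let
$e\colon QY\to Y$ be the stable map adjoint to the identity of $QY$. The stable
Hopf invariant is a natural stable map
\[
h\colon QY\to D_2Y
\]
with the following properties, where $\Delta$ is the reduced diagonal.
\begin{enumerate}[(H1)]
\item The restriction of $h$ to $Y$ has a natural null homotopy. So $h$ induces
a map $QY/Y\to D_2Y$.
\item There is a natural homotopy
$\tr\circ h\simeq\Delta\circ e-(e\wedge e)\circ\Delta$.
\item If $Y$ is $(m-1)$-connected, $m\ge2$, then the stable map $QY/Y\to D_2Y$
is $(3m-1)$-connected.
\end{enumerate}
See \cite{CR}, \cite{KHopf} and \cite{Milgram}. The sign of $h$ varies in the
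literature, which does not affect the vanishing of $\sigma$.

Since we rely on naturality, we recall the construction of \cite{CR}. Both
$\Delta e$ and $(e\wedge e)\Delta$ are genuinely $\Z_2$-equivariant stable maps
$QY\to Y\wedge Y$. They agree on $Y$, and both induce $e$ on geometric fixed
points. Their difference therefore lifts naturally to the fiber $D_2Y$ of the
map from fixed points to geometric fixed points. This lift is $h$, and (H1) and
(H2) hold by construction.

Property (H3) is the stable EHP sequence. For this model of $h$ it may be seen
as follows. The configuration space filtration of $QY$ gives a natural
$(3m-1)$-connected map $D_2Y\to QY/Y$. Its composite with $h$ is a self-map of
the homogeneous functor $D_2$. By (H2), the composite is $-1$ on the cross effect
$Y_1\wedge Y_2\subset D_2(Y_1\vee Y_2)$, so it is an equivalence
\cite[\S3]{Goodwillie}.

\section{The surgery obstruction of a normal map}\label{sec:obstruction}

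\subsection{Stable sections}
For an unbased space $F$, let $RF$ be the fiber of $Q(F_+)\to QS^0$ over $1$.
There is a natural map $F\to RF$. A base point in $F$ splits $Q(F_+)$ as
$QF\times QS^0$, and so identifies $F\to RF$ with $F\to QF$.

For a space $V$ over $X$ with fibers $V_x$, apply $R$ fiberwise to obtain a map
$V\to R_XV$ over $X$. A \emph{stable section} of $V$ is a section $\tau$ of
$R_XV$. It amounts to a family of stable maps $\tau_x\colon S^0\to(V_x)_+$,
together with a fiberwise homotopy from the composites $S^0\to(V_x)_+\to S^0$ to
the identity.

The inclusions $V_x\to\tilde V$, for $x\in\tilde X$, define a natural
equivariant map $\widetilde{R_XV}\to Q(\tilde V_+)$ under $\tilde V$. Hence a
stable section induces an equivariant map, as well as a map of Thom spectra:
\[
\tilde\tau\colon\tilde X_+\to Q(\tilde V_+),\qquad
\tau^\xi\colon X^\xi\to V^\xi .
\]
The Thom isomorphism is natural for fiberwise stable maps, so $\tau^\xi$ and
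$e\tilde\tau$ induce the same homomorphism $H_*(X;\Z^w)\to H_*(V;\Z^w)$.

Let $\nabla\colon V^\xi\to\tilde V_+\wedge_\pi\tilde X^\xi$ be induced by the
diagonal. Ranicki's \emph{umkehr map} $f^!\colon\tilde X_+\to\tilde M_+$ is the
equivariant $S$-dual of $\tilde M^\xi\to\tilde X^\xi$, for the dualities defined
by $\alpha_M$ and $\alpha_X$ \cite[\S\S3--4]{R2}. In other words, it is the
equivariant stable map characterized up to homotopy by
\begin{equation}\label{eq:umkehr}
(f^!\wedge1)\nabla\alpha_X=\nabla\alpha_M
\quad\text{in }\pi_d(\tilde M_+\wedge_\pi\tilde X^\xi).
\end{equation}

\begin{lem}\label{lem:tau}
The map $f\colon M\to X$ has a stable section $\tau$ such that
$\tau^\xi\alpha_X=\alpha_M$ and $e\tilde\tau\simeq f^!$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be a parametrized spectrum over $X$ with bounded below fibers.
Let $\Gamma\mathcal E$ be its spectrum of sections, and put
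$\mathcal E^\xi=\colim_X(\mathcal E\wedge\xi)$. The rule
$\tau\mapsto\tau^\xi\alpha_X$ defines a natural map
\[
\Gamma\mathcal E\to\Sigma^{-d}\mathcal E^\xi ,
\]
which is an equivalence (cf.~\cite{Kdual}). Indeed, for Eilenberg--Mac\,Lane
fibers it is cap product with $[X]$. Both sides preserve cofiber sequences and,
as $X$ is homotopy finite, both become highly connected when the fibers do. So
the general case follows from the fiberwise Postnikov tower.

Take $\mathcal E_x=\Sigma^\infty(M_x)_+$, so that $\mathcal E^\xi=M^\xi$, and let
$\tau$ be the section corresponding to $\alpha_M$. Its image in the constant
family $S^0$ corresponds to $f_*\alpha_M=\alpha_X$, and is thus homotopic to $1$.
A choice of homotopy makes $\tau$ a stable section. Finally, $\nabla$ is natural
for fiberwise stable maps, so
$(e\tilde\tau\wedge1)\nabla\alpha_X=\nabla\tau^\xi\alpha_X=\nabla\alpha_M$.
This is \eqref{eq:umkehr}.
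\end{proof}

\subsection{The quadratic kernel}
Fix $\tau$ as in the lemma and take $f^!=e\tilde\tau$. Let $K_M$ be the cofiber
of $f^!$, and put $C=C_*(K_M)$. Since $f_*f^!_*\simeq1$, the map $f_*$ and the
projection to $C$ give an equivalence
\begin{equation}\label{eq:split}
C_*(\tilde M)\simeq C_*(\tilde X)\oplus C .
\end{equation}
Let $\psi\in H_d^w(D_2C)$ be the image of $[X]$ under
\[
\tilde X_+\xrightarrow{\ \tilde\tau\ }Q(\tilde M_+)\xrightarrow{\ h\ }
D_2(\tilde M_+)\longrightarrow D_2K_M .
\]
On chains, $h\tilde\tau$ is Ranicki's quadratic construction on $f^!$
\cite[prop.~1.5]{R2}, \cite{CR}. So $(C,\psi)$ is the quadratic Poincar\'e
complex of \cite[prop.~2.3]{R2}, whose cobordism class is by definition
$\sigma(f)$.

Consequently, $\sigma(f)=0$ means that $(C,\psi)$ has a \emph{null cobordism}
\cite[\S3]{R1}. This consists of a map $j\colon C\to E$ to a finite complex and
a class
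\[
\theta\in H^w_{d+1}(D_2E/D_2C),\qquad\partial\theta=\psi,
\]
subject to one condition. Let $\bar\theta\in H^w_{d+1}(E/C\otimes E)$ be the
image of $\theta$ under
\[
D_2E/D_2C\xrightarrow{\ \tr\ }(E\otimes E)/(C\otimes C)\longrightarrow
E/C\otimes E .
\]
The condition is that slant product with $\bar\theta$ be an equivalence
$E^{d+1-*}\to E/C$.

From now on we set
\[
m=\lceil d/2\rceil,\qquad\text{so that}\quad m\ge2\quad\text{and}\quad
d\le 2m\le d+1 .
\]
The next lemma is standard and purely algebraic.

\begin{lem}\label{lem:algebra}
If $\sigma(f)=0$, the null cobordism can be chosen so that $E/C$ is finite of
dimension $\le d+1-m$. By duality, $E$ is then $(m-1)$-connected.
\end{lem}

\begin{proof}
Put $n=d+1$. By \cite[prop.~3.4]{R1}, passing to $T=E/C$ identifies
$n$-dimensional quadratic Poincar\'e pairs, up to homotopy equivalence, with
connected $n$-dimensional quadratic complexes $(T,\chi)$, where
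$\chi\in H^w_n(D_2T)$. The boundary of the pair is unchanged by algebraic
surgery on $(T,\chi)$ \cite[prop.~4.1]{R1}. Such a surgery can be done on any map
$g\colon T\to N$ with $g_*\chi=0$, where $N$ is a finitely generated free
complex in degrees $1,\dots,n$. It replaces $T$ by the cone of a map from
$N^{n-*}$ to the fiber of $g$.

Take $T$ finitely generated and free in degrees $0,\dots,n$, and let $N$ be its
quotient by the $(n-m)$-skeleton. Then $H_n^w(D_2N)=0$, because $2(n-m+1)>n$.
The fiber of $g$ has dimension $\le n-m$, and $N^{n-*}$ has dimension $\le m-1$.
As $m\le n-m$, the new complex has dimension $\le n-m$.
\end{proof}

\section{Attaching cells}\label{sec:cells}

We use the Hurewicz theorem in the following form. If $(B,V)$ is an
$n$-connected pair of simply connected spaces, $n\ge2$, then
$\pi_k(B,V)\to H_k(B,V)$ is onto for $k\le n+2$. Indeed, in this range
$\pi_k(B,V)\to\pi_k(B/V)$ is onto by homotopy excision, and
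$\pi_k(B/V)\to \tilde H_k(B/V)$ is onto because $B/V$ is $n$-connected
\cite[prop.~4.28 and \S4.2, ex.~23]{Hatcher}.

\begin{lem}[Compare {\cite{Wall}}]\label{lem:cells}
Let $n\ge2$, and let $B$ be a connected space with fundamental group $\pi$. Let
$g\colon A\to B$ be a map which can be made $n$-connected by attaching finitely
many cells of dimension $\le n$ to $A$. Suppose that $g_*$ factors as
\[
C_*(\tilde A)\xrightarrow{\ \iota\ }G\xrightarrow{\ \rho\ }C_*(\tilde B),
\]
where $\rho$ is $n$-connected and the cone of $\iota$ is finite of dimension
$\le n+2$. Then $g$ factors as $A\subset V\to B$, where
\begin{enumerate}[(i)]
\item $V$ is obtained from $A$ by attaching finitely many cells, and $V\to B$ is
$n$-connected;
\item there is an equivalence $c\colon C_*(\tilde V)\to G$ under $C_*(\tilde A)$
and over $C_*(\tilde B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with any $V$ as in (i) whose cells outside $A$ have dimension $\le n$.
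Since $\rho$ is $n$-connected, there is a chain map $c\colon C_*(\tilde V)\to G$
under $C_*(\tilde A)$ and over $C_*(\tilde B)$. Let $P$ be its cone. Then $P$ is
finite of dimension $\le n+2$, and the cofiber sequence
\[
P\to C_*(\tilde B,\tilde V)\to\operatorname{cone}(\rho)
\]
shows that $H_k(P)=0$ for $k<n$. We enlarge $V$ until $P$ is acyclic.

Any class $y\in H_k(P)$ with $n\le k\le n+2$ can be coned off, as follows. Its
image in $H_k(\tilde B,\tilde V)$ comes from $\pi_k(B,V)$, by the Hurewicz
theorem. Attach the corresponding $k$-cell to obtain $V\subset V'\to B$, which
again satisfies (i). Now $G$ is the pullback of
$C_*(\tilde B)\to C_*(\tilde B,\tilde V)$ to $P$, and $C_*(\tilde V')$ is its
further pullback along $y\colon\Sigma^k\Lambda\to P$. So $c$ extends to a map
$C_*(\tilde V')\to G$ over $C_*(\tilde B)$, whose cone is the cone of $y$.

The lowest homology module of a finite complex is finitely generated. So
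finitely many such moves kill $H_n(P)$ and then $H_{n+1}(P)$, and $P$ remains
finite of dimension $\le n+2$. Its only remaining homology, $H_{n+2}(P)$, is
therefore finitely generated and stably free. Coning off $0\in H_{n+1}(P)$ adds
a copy of $\Lambda$ to this module, so we may assume that it is free. Finally,
cone off a basis.
\end{proof}

\begin{cor}\label{cor:section}
Let $q\colon Z\to X$ be a $(2m-1)$-connected fibration, and let
$z\in H_d(Z;\Z^w)$ satisfy $q_*z=[X]$. Then $q$ has a section $t$ with
$t_*[X]=z$.
\end{cor}

\begin{proof}
Put $n=2m-2\ge2$. The complex $G=C_*(\tilde X)^{d-*}$ is finite of dimension
$\le d\le n+2$. Define
\[
\rho\colon G\to C_*(\tilde Z),\qquad\rho(a)=q^*a\cap z .
\]
Then $q_*\rho$ is cap product with $[X]$, an equivalence. As $q$ is
$(n+1)$-connected, $\rho$ is $n$-connected. For the same reason, a finite
$n$-skeleton of $X$ lifts to an $n$-connected map to $Z$.

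Lemma \ref{lem:cells}, with $A=\emptyset$, realizes $\rho$ by an $n$-connected
map $v\colon V\to Z$. The composite $qv$ is an isomorphism on $\pi_1$ and on the
homology of universal covers, so it is a homotopy equivalence. Thus
$v\circ(qv)^{-1}$ is homotopic to a section $t$. On $H_d^w$, the map $\rho$
sends $1\in H^0(X;\Z)=H^w_d(G)$ to $z$. Hence $z$ is in the image of $t_*$, and
$z=t_*q_*z=t_*[X]$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Assume that $\sigma(f)=0$, and choose $(j\colon C\to E,\theta)$ as in Lemma
\ref{lem:algebra}.

\subsection{The space $W$}
By \eqref{eq:split}, the chain map $f_*$ factors as
\[
C_*(\tilde M)\simeq C_*(\tilde X)\oplus C\xrightarrow{\ 1\oplus j\ }
C_*(\tilde X)\oplus E\longrightarrow C_*(\tilde X).
\]
The projection on the right is $m$-connected, and the cone $E/C$ of $1\oplus j$
is finite of dimension $\le m+1$. Since $M$ and $X$ are homotopy finite, Lemma
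\ref{lem:cells} applies with $n=m$. It realizes this factorization by maps
\[
M\xrightarrow{\ i\ }W\xrightarrow{\ p\ }X ,
\]
where $W$ is homotopy finite and $p$ is $m$-connected.

The composite $i\tau$ is a stable section of $W$. Let $K_W$ be the cofiber of
the associated stable map $\tilde\imath f^!\colon\tilde X_+\to\tilde W_+$. It is
the pushout of $K_M\leftarrow\tilde M_+\to\tilde W_+$. Hence
$C_*(K_M)\to C_*(K_W)$ is identified with $j\colon C\to E$.

\subsection{The section}
Define a fibration $q\colon Z\to X$ by the pullback
\begin{equation}\label{eq:Z}
\vcenter{\xymatrix{
Z\ar[r]\ar[d]_q & W\ar[d]\\
X\ar[r]_-{i\tau} & R_XW
}}
\end{equation}
of spaces over $X$. A section of $q$ is a section of $W$ together with a
homotopy to it from $i\tau$, through stable sections.

The square \eqref{eq:Z} and (H1) give a commutative diagram of equivariant
stable maps
\begin{equation}\label{eq:kappa}
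\vcenter{\xymatrix{
\tilde X_+\ar[r]^-{\tilde\tau}\ar[d] & Q(\tilde M_+)\ar[r]^-h\ar[d] &
D_2(\tilde M_+)\ar[r]\ar[d] & D_2K_M\ar[d]\\
\tilde X/\tilde Z\ar[r] & Q(\tilde W_+)/\tilde W_+\ar[r]_-h &
D_2(\tilde W_+)\ar[r] & D_2K_W ,
}}
\end{equation}
where $\tilde X/\tilde Z$ is the cofiber of $\tilde Z_+\to\tilde X_+$. Let
$\kappa$ be the composite along the bottom row.

\begin{lem}\label{lem:kappa}
The map $q$ is $(2m-1)$-connected, and $\kappa$ is $(2m+1)$-connected.
\end{lem}

\begin{proof}
Fix $x\in\tilde X$. Let $F$ and $\Phi$ be the fibers of $\tilde W$ and
$\tilde Z$ over $x$, and choose a base point in $F$. Then $F$ is
$(m-1)$-connected, and $\Phi$ is a fiber of $F\to RF\simeq QF$. By the
Freudenthal theorem, $\Phi$ is $(2m-2)$-connected. This proves the first claim.

The spectrum $K_W$ is the colimit over $\tilde X$ of the fiberwise cofiber of
$i\tau$. As $RF$ is connected, $(i\tau)_x\colon S^0\to F_+$ is homotopic to the
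inclusion of the base point. So $F_+\to\tilde W_+\to K_W$ factors through a
stable map $F\to K_W$, which is $(m+1)$-connected by Lemma \ref{lem:fiber}. Its
source and target are $(m-1)$-connected, so $D_2F\to D_2K_W$ is
$(2m+1)$-connected.

Let $S\Phi$ be the unreduced suspension, which is $(2m-1)$-connected. The fiber
inclusions
\[
S\Phi\to\tilde X/\tilde Z\qquad\text{and}\qquad S\Phi\to QF/F
\]
are stably $(2m+1)$-connected, by Lemma \ref{lem:fiber} applied over the simply
connected spaces $\tilde X$ and $QF$. By the naturality of $h$ for the based
maps $\tilde W_+\leftarrow F_+\to F$, the restriction of $\kappa$ to $S\Phi$ is
\[
S\Phi\longrightarrow QF/F\xrightarrow{\ h\ }D_2F\longrightarrow D_2K_W .
\]
All three maps are $(2m+1)$-connected, the middle one by (H3) and $m\ge2$. It
follows that $\kappa$ is $(2m+1)$-connected.
\end{proof}

The outer columns of \eqref{eq:kappa} give a map of exact sequences
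\[
\xymatrix@C=15pt{
H^w_{d+1}(\tilde X/\tilde Z)\ar[r]\ar[d]_{\kappa_*} &
H^w_d(\tilde Z_+)\ar[r]^-{q_*}\ar[d]_{\zeta} &
H^w_d(\tilde X_+)\ar[r]\ar[d] &
H^w_d(\tilde X/\tilde Z)\ar[d]^{\kappa_*}\\
H^w_{d+1}(D_2E)\ar[r] &
H^w_{d+1}(D_2E/D_2C)\ar[r]_-{\partial} &
H^w_d(D_2C)\ar[r] &
H^w_d(D_2E).
}
\]
The third vertical map sends $[X]$ to $\psi=\partial\theta$. By Lemma
\ref{lem:kappa} and the inequality $d\le2m$, the right vertical map is
one-to-one and the left one is onto. The former shows that $[X]$ lifts to
$H_d^w(\tilde Z_+)$. The latter allows us to correct the lift to a class $z$
with
\[
q_*z=[X]\qquad\text{and}\qquad\zeta(z)=\theta .
\]

By Corollary \ref{cor:section}, $q$ has a section $t$ with $t_*[X]=z$. It
consists of a section $s$ of $W$ and a homotopy $U$ of stable sections from
$i\tau$ to $s$. Using a mapping cylinder, regard
\[
\partial W:=M\amalg X'
\]
as a subspace of $W$, where $X'$ is a copy of $X$ included by $s$. Then $p$
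extends $f\amalg\mathrm{id}$, and $U$ is a map of triads over $X$,
\[
U\colon(X\times I;X\times0,X\times1)\to(R_XW;R_XM,X').
\]

\subsection{The normal invariant}
On Thom spectra, $U$ gives a homotopy from $i^\xi\tau^\xi$ to $s^\xi$. Orient $I$
so that $\partial[I]=[0]-[1]$, and apply this homotopy to $\alpha_X$. Since
$\tau^\xi\alpha_X=\alpha_M$, we obtain a class
\[
\beta\in\pi_{d+1}(W^\xi,(\partial W)^\xi),\qquad
\partial\beta=\alpha_M-\alpha_X .
\]
On covers, $U$ gives a map $\tilde U\colon(\tilde X\times I)_+\to Q(\tilde W_+)$,
and so a stable map of triads
$u=e\tilde U\colon(\tilde X\times I)_+\to\tilde W_+$. The Hurewicz image of
$\beta$ is
\[
[W]=u_*[X\times I]\in H_{d+1}(W,\partial W;\Z^w).
\]
By \S\ref{subsec:normal}, it remains only to show that $[W]$ is a fundamental
class.

\subsection{Duality}
We have $K_W/K_M\simeq\tilde W/\tilde M$. Moreover, $u$ is a homotopy from
$\tilde\imath f^!$ to $\tilde s$, so it identifies the projection
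$\tilde W_+\to K_W$ with $\tilde W_+\to\tilde W/\tilde X'$. Therefore
\begin{equation}\label{eq:identify}
C_*(\tilde W,\tilde M)\simeq E/C\qquad\text{and}\qquad
C_*(\tilde W,\tilde X')\simeq E .
\end{equation}

Composing (H2) with $\tilde U$ gives a homotopy
\begin{equation}\label{eq:transfer}
\tr\circ h\circ\tilde U\ \simeq\ \Delta\circ u-(u\wedge u)\circ\Delta
\end{equation}
of equivariant stable maps $(\tilde X\times I)_+\to\tilde W_+\wedge\tilde W_+$.
By naturality, the three maps and the homotopy carry $\tilde X\times0$ into
$\tilde M_+\wedge\tilde M_+$ and $\tilde X\times1$ into
$\tilde X'_+\wedge\tilde X'_+$. Both of these subspaces are collapsed in
$\tilde W/\tilde M\wedge\tilde W/\tilde X'$. So we may evaluate
\eqref{eq:transfer} on $[X\times I]$ to get an equation in
\[
H^w_{d+1}(\tilde W/\tilde M\wedge\tilde W/\tilde X')\cong
H^w_{d+1}(E/C\otimes E).
\]
Its three terms are as follows.

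\begin{enumerate}[(1)]
\item \emph{The map $\tr\circ h\circ\tilde U$ gives $\bar\theta$.} By (H1),
$h\tilde U$ has a preferred null homotopy on $\tilde X\times1$. It therefore
carries $[X\times I]$ to a class
\[
\omega\in H^w_{d+1}\bigl(D_2(\tilde W_+)/D_2(\tilde M_+)\bigr).
\]
The map $\zeta$ is defined by the same procedure, applied to the homotopy
$Z\times I\to R_XW$ in \eqref{eq:Z} and followed by projection to
$D_2K_W/D_2K_M$. Since $U$ is the restriction of that homotopy along $t$, the
class $\omega$ projects to $\zeta(t_*[X])=\theta$. The null homotopy takes place
in $D_2(\tilde X'_+)$, so its transfer is collapsed in
$\tilde W/\tilde M\wedge\tilde W/\tilde X'$. Hence the term in question is the
image of $\tr(\omega)$. By the naturality of the transfer, this is $\bar\theta$.

\item \emph{The map $\Delta\circ u$ gives $\Delta_*[W]$}, by the formula for
$[W]$.

\item \emph{The map $(u\wedge u)\circ\Delta$ gives zero}, since it factors
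through the contractible space
\[
\bigl((\tilde X\times I)/(\tilde X\times0)\bigr)\wedge
\bigl((\tilde X\times I)/(\tilde X\times1)\bigr).
\]
\end{enumerate}

We conclude that $\Delta_*[W]=\bar\theta$. Slant product with $\Delta_*[W]$ is
cap product with $[W]$. So under \eqref{eq:identify}, the map
\[
\cap[W]\colon C_*(\tilde W,\tilde X')^{d+1-*}\to C_*(\tilde W,\tilde M)
\]
is the equivalence $E^{d+1-*}\to E/C$ of the null cobordism.

Finally, for any local coefficients (twisted by $w$ in the lower row), cap
product gives a map of long exact sequences, commuting up to sign:
\[
\xymatrix@C=14pt{
\cdots\ar[r] & H^k(W,X')\ar[r]\ar[d]_{\cong} & H^k(W)\ar[r]\ar[d] &
H^k(X')\ar[r]\ar[d]^{\cong} & \cdots\\
\cdots\ar[r] & H_{d+1-k}(W,M)\ar[r] & H_{d+1-k}(W,\partial W)\ar[r] &
H_{d-k}(X')\ar[r] & \cdots
}
\]
The left vertical map is an isomorphism by what was just shown, since
$\pi_1(W)=\pi$. The right one is duality for $X$. By the five lemma,
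$(W,\partial W)$ is a Poincar\'e pair with fundamental class $[W]$. Thus
$(W,p,\beta)$ is a normal cobordism from $f$ to the identity of $X$. \qed

\end{document}
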